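\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{aside}{\bigskipamount}{\bigskipamount}{\footnotesize}{}{\footnotesize\itshape}{.}{.5em}{}
\theoremstyle{aside}
\newtheorem{digression}[theorem]{Digression}

\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\ev}{ev}
\def\C{\mathbb{C}} \def\Z{\mathbb{Z}} \def\one{\mathbf{1}} \def\e{\epsilon} \def\p{\partial}
\def\cA{\mathcal{A}} \def\cD{\mathcal{D}} \def\cJ{\mathcal{J}} \def\cK{\mathcal{K}}
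\def\cT{\mathcal{T}} \def\cU{\mathcal{U}} \def\cX{\mathcal{X}}
\def\cf{\mathfrak{f}} \def\cg{\mathfrak{g}} \def\ch{\mathfrak{h}} \def\ck{\mathfrak{k}}

\begin{document}

\title[Hirota and Lax equations for Dubrovin--Zhang hierarchies]{Hirota equations and Lax representation for all semi-simple Dubrovin--Frobenius manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary semi-simple Dubrovin--Frobenius manifold. We construct Hirota quadratic equations for its total descendent potential, in all descendent times and with no assumption on the monodromy group, and we prove that their admissible solutions are exactly the tau-functions of the Dubrovin--Zhang hierarchy. From these equations we derive a Lax representation of the hierarchy, with a scalar Lax operator that quantizes Dubrovin's superpotential. The absence of poles in the Lax pair determines the hierarchy through an explicit residue recursion. We also obtain a Lax representation by energy-dependent Schr\"odinger operators, and multi-soliton tau-functions.
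\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Dubrovin and Zhang~\cite{DZ} attach to every calibrated semi-simple Dubrovin--Frobenius manifold $M$ of rank $N$ a hierarchy of commuting evolutionary equations for $N$ unknown functions $w$. The total descendent potential $\cD$ of $M$ is one of its tau-functions. For $N=1$ this is the KdV hierarchy, which can also be defined by Hirota quadratic equations or by Lax equations. For $N>1$ such descriptions have been found only for special $M$.

\begin{digression}[on the Givental--Milanov method]
Givental~\cite{Giv03} built vertex operators from the periods of the $A_{n-1}$ singularity and reduced the Hirota equations for $\cD$ to those of KdV, by a computation near each critical value $\lambda=u_i$. The method was extended to the simple singularities~\cite{GM}, to the projective line and its Fano orbifolds~\cite{MT,MST,CM}, and recently to three elliptic orbifold lines~\cite{Mil26}. In~\cite{MST,Mil26} one series of times is frozen. Carlet, van de Leur, Posthuma, and Shadrin applied it to the manifolds that govern the higher genera Catalan numbers and hypermaps~\cite{CLPS21,CLPS22}.

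In all these cases the monodromy group is a finite, affine, or elliptic Weyl group, and this is what allows one to sum vertex operators over an orbit. Whether Hirota equations exist for every semi-simple Dubrovin--Frobenius manifold is asked in~\cite{CM}, and an intrinsic general construction is the stated long-term aim of~\cite{CLPS21}. Both~\cite{CLPS21} and~\cite{CLPS22} also point out that the equivalence of this approach with that of Dubrovin and Zhang is not known.
\end{digression}

We give both descriptions for an arbitrary $M$. The Hirota equations involve a single pair of vertex operators $\Gamma^\pm(\lambda)$ and have the form
\begin{equation}\label{eq:introH}
\oint_\gamma \lambda^m\,c(\lambda)\,(\Gamma^+\tau)(t+\e y)\,(\Gamma^-\tau)(t-\e y)\,d\lambda=0,\qquad m\geq0 .
\end{equation}
The loop $\gamma$ starts near $\lambda=\infty$ and goes twice around each of the canonical coordinates $u_1,\dots,u_N$. The integrand can be continued along $\gamma$ when the Taylor coefficients of $\log\tau$ satisfy a finiteness condition, which we call admissibility. We prove that \emph{$\tau$ is a tau-function of the Dubrovin--Zhang hierarchy if and only if it is admissible and satisfies~\eqref{eq:introH}} (Theorem~\ref{thm:main}).

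We then prove that \emph{the Dubrovin--Zhang hierarchy is equivalent to Lax equations}
\begin{equation}\label{eq:introL}
\e\,\frac{\p L}{\p t^\alpha_k}=[B_{\alpha,k},L],\qquad L=\lambda(p,w)+\e L_1(p,w,w_x)+\cdots,\qquad p=\e\p_x,
\end{equation}
where $\lambda(p,w)$ is Dubrovin's superpotential (Theorem~\ref{thm:Lax}). The essential point is that the symbols $L$ and $B_{\alpha,k}$ have no poles at the critical points of the superpotential. This property determines the hierarchy, and it gives a recursion that computes the flows from the periods of $M$ (Theorem~\ref{thm:recursion}). There is also a Lax representation by $N$ second order differential operators that depend on a spectral parameter (Theorem~\ref{thm:Schr}). By Teleman's theorem~\cite{Tel}, all of this applies to the Gromov--Witten theory of any smooth projective variety with convergent semi-simple quantum cohomology, for instance $\C\mathbb{P}^n$.

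\begin{digression}[on Lax representations]
The closest earlier result on the general problem is~\cite{CLPS14}, where Hirota and Lax equations are found for a first order deformation of $N$ copies of KdV along the Givental group. The superpotential goes back to Dubrovin~\cite[Lecture 5]{Dub}. Its curve is used as a spectral curve for the topological recursion in~\cite{DNOPS,XZ}. Our passage from~\eqref{eq:introH} to~\eqref{eq:introL} is modelled on the classical one for KP~\cite{DJKM}, with residues at the critical points in place of the residue at infinity.
\end{digression}

The proof has three steps. First, we construct one period vector that has the KdV singularity at all the points $u_i$ at once, so that no sum over an orbit is needed. That $\cD$ satisfies~\eqref{eq:introH} then follows from Givental's local computation~\cite{Giv03}, which we reproduce. Second, we show that these local conditions are complete: they hold for all tau-functions and they determine a solution from its initial data. Third, we prove a fundamental lemma that turns them into the regularity of $L$ and $B_{\alpha,k}$. The second and third steps are the main contribution.

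All results are formal in $\e$, as is the hierarchy itself, and local near a point with distinct canonical coordinates. The generality comes with analytic continuation in $\lambda$. We do not claim that~\eqref{eq:introH} reduces to a residue at $\lambda=\infty$, as it does in the classical examples, or that $L$ is polynomial or rational in $p$.

\subsection*{Organization of the paper}
Section~\ref{sec:M} recalls the potentials and the hierarchy and defines admissible series. In Section~\ref{sec:periods} we construct the period vector and the superpotential, and in Section~\ref{sec:vertex} the vertex operators. In Section~\ref{sec:HQE} we prove the Hirota equations for $\cD$. In Section~\ref{sec:equiv} we identify their solutions with the tau-functions and write down the solitons. Section~\ref{sec:Lax} contains the Lax formulation.

\subsection*{Notation}
\begin{itemize}
\item $H$: the space of flat vector fields, with metric $(\,,)$, product $\bullet$, and unit $\one$.
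\item $D_a$: the derivative on $M$ along $a\in H$.
\item $y_k$, $y_+$, $y_-$: the coefficient of $z^k$ in a series $y$, and its parts with $k\geq0$ and $k<0$.
\item $\Omega(\cf,\cg)=\res_z(\cf(-z),\cg(z))\,dz$: Givental's symplectic form.
\item $\p_y$: the derivative along $y\in H[z]$ in the times $t=\sum_{k\geq 0} t_kz^k$; $\p_x=\p_\one$.
\item A superscript $\circ$ denotes the value at the base point $v^\circ\in M$.
\end{itemize}

\section{The Dubrovin--Frobenius manifold and its hierarchy}\label{sec:M}

\subsection{The calibration and the $R$ matrix}
Let $\cU$ be the multiplication by the Euler vector field and $\mu$ the grading operator. Fix a point $v^\circ$ where the eigenvalues $u_1,\dots,u_N$ of $\cU$ are distinct. From now on $M$ is a sufficiently small polydisc around $v^\circ$. The $u_i$ are coordinates on $M$. The normalised idempotents $e_1,\dots,e_N$ form an orthonormal frame, and $(e_i,\one)\neq0$.

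The deformed flatness equations are
\begin{equation}\label{eq:flat}
zD_aY=a\bullet Y,\qquad -z\p_zY=(\mu+\cU/z)Y .
\end{equation}
A calibration is a series $S=1+S_1z^{-1}+\cdots$ with $S^*(-z)S(z)=1$ such that $Sz^{-\mu}z^{-\rho}$ solves~\eqref{eq:flat} for a constant nilpotent $\rho$. We fix one and embed $M$ in $H$ by $v=S_1\one$. Solutions of~\eqref{eq:flat} grow at most exponentially in $1/z$ in sectors at $z=0$. So $S$ is an entire function of exponential type in $1/z$, and for some $C$, uniformly on $M$,
\begin{equation}\label{eq:Sbound}
\|S_k\|\leq C^{k+1}/k!\,.
\end{equation}
Let $R=1+R_1z+\cdots\in\mathrm{End}(H)[[z]]$ be the unique series such that the vectors $e^{u_i/z}Re_i$ solve~\eqref{eq:flat}. It satisfies $R^*(-z)R(z)=1$.

For $y,y'\in H[z]$ put
\[
\bar y=[Sy]_+,\qquad W(y,y')=\Omega(\bar y,Sy').
\]
The map $y\mapsto\bar y$ is unitriangular and the form $W$ is symmetric. Both depend on $v\in M$. For $a\in H$ we have $\bar a=a$ and $W(a,\one)=(a,v)$. The properties of $S$ give
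\begin{gather}
D_a\bar y=a\bullet[\bar y/z]_+,\qquad D_aW(y,y')=(a\bullet\bar y_0,\bar y'_0),\label{eq:DW}\\
W([y/z]_+,y')+W(y,[y'/z]_+)=(\bar y_0,\bar y'_0)-(y_0,y'_0).\label{eq:Wstring}
\end{gather}

\subsection{The potentials}\label{sec:pot}
We recall Givental's formula~\cite{Giv01} at the point $v^\circ$, with the ancestor variables divided by $\e$. Let $\C[y]$ be the ring of polynomials in the components of $y_0,y_1,\dots$. Define a symmetric form $V$ and a second order operator $\Delta$ with constant coefficients by
\[
V(\cg,\cg')=\Omega([R\cg_-]_+,R\cg'_-),\qquad \Delta\, e^{\Omega(\cg,y)}=\tfrac12V(\cg,\cg)\,e^{\Omega(\cg,y)} .
\]
The quantization of $R$ acts on $\C[y][[\e]]$ by $(\hat RZ)(y)=(e^\Delta Z)(R^{-1}y)$.

Let $\tau_i(y)\in1+\e\,\C[y][[\e]]$ be the Witten--Kontsevich tau-function with the dilaton-shifted argument $(\e y-zR^{-1}\one,e_i)$, normalised by $\tau_i(0)=1$. By~\cite{Kon} it is a tau-function of KdV in the standard times $T_{2l+1}=(y_l,e_i)/(2l+1)!!$. The ancestor and descendent potentials are
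\begin{equation}\label{eq:Givental}
\cA=\hat R\prod_{i=1}^N\tau_i,\qquad \cD(t)=e^{(F_{\mathrm{aff}}(t)+\frac12W^\circ(t,t))/\e^2}\,\cA(\bar t^{\,\circ}/\e).
\end{equation}
Here $F_{\mathrm{aff}}$ is an affine function, and the times are counted from the point $v^\circ$ of the small phase space.

\subsection{The Dubrovin--Zhang hierarchy}
Let $\cJ=\mathcal{O}(M)[w_x,w_{xx},\dots]$ be the ring of differential polynomials of a point $w\in M$. For $\tau=e^{F/\e^2}$ with $F\in\C[[t,\e]]$ define $w(t)$ by $(w,a)=\p_x\p_aF$, $a\in H$. If the constant term of $w(t)$ is $v^\circ$, substitution defines a homomorphism $\ev_\tau\colon\cJ[[\e]]\to\C[[t,\e]]$.

We use the following known properties of $F=\e^2\log\cD=\sum_g\e^{2g}F_g$ and $v(t)=w(t)|_{\e=0}$.
\begin{enumerate}
\item[(a)] $\p_y\p_{y'}F_0$ is the value of $W(y,y')$ at $v(t)$, and $v(x\one)=v^\circ+x\one$ \cite{DZ,Giv01}.
\item[(b)] For $g\geq1$, $F_g$ is a holomorphic function of $v,v_x,\dots,\p_x^{3g-2}v$ near $(v^\circ,\one,0,\dots)$. Its partial derivatives are rational in $v_x,v_{xx},\dots$ with coefficients in $\mathcal{O}(M)$, with powers of the $\p_xu_i$ as denominators \cite{DZ}.
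\item[(c)] $\p_y\p_{y'}F=\ev_\cD\Theta(y,y')$ for some $\Theta(y,y')\in\cJ[[\e^2]]$ \cite{BPS}.
\end{enumerate}
By (a) and~\eqref{eq:DW} we have $\p_yv=v_x\bullet\bar y_0$, so the linear part of $\p_x^kv(t)$ is $\bar t^{\,\circ}_k$. These linear parts are independent. Hence \emph{$\ev_\cD$ is injective}.

The Dubrovin--Zhang hierarchy is the family of derivations $\p_y$ of $\cJ[[\e]]$, commuting with $\p_x$, given by
\begin{equation}\label{eq:DZ}
(\p_yw,a)=\p_x\Theta(y,a),\qquad a\in H,\quad y\in H[z].
\end{equation}
By injectivity they commute, and $\p_{y''}\Theta(y,y')$ is symmetric in its three arguments. A \emph{tau-function} is a series $\tau=e^{F/\e^2}$ such that $w(t)$ has constant term $v^\circ$ and $\p_y\p_{y'}F=\ev_\tau\Theta(y,y')$ for all $y,y'$.

We call a multilinear form on $H[[z]]$ \emph{finite} if, for some $m$, it vanishes whenever one argument lies in $z^mH[[z]]$. A series in $\e$ is finite if each of its coefficients is.

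\begin{lemma}\label{lem:K}
There are finite symmetric $n$-linear forms $K^{(n)}$ with values in $\cJ[[\e^2]]$ such that
\begin{equation}\label{eq:K}
\begin{aligned}
\Theta(y,y')&=W(y,y')+K^{(2)}(\bar y,\bar y'),\\
\p_{y^n}\cdots\p_{y^3}\Theta(y^1,y^2)&=K^{(n)}(\bar y^1,\dots,\bar y^n),\qquad n\geq3,
\end{aligned}
\end{equation}
where $W$ and the bars are taken at $w$. We have $K^{(2)}=\sum_{g\geq1}\e^{2g}K_g$ with $K_g(a,\one)=0$ for $a\in H$. The coefficient of $\e^{2g}$ in $K^{(n)}$ is determined by $K_1,\dots,K_g$.
\end{lemma}

\begin{proof}
By~\eqref{eq:DW}, the derivative with respect to any jet variable of $W$, or of a finite form in barred arguments, is a finite form in barred arguments. Since $\p_yv=v_x\bullet\bar y_0$, property (b) shows that $\p_y\p_{y'}F_g$ is such a form for $g\geq1$, with coefficients depending on the jets of $v$. Now invert the substitution $w=v+O(\e^2)$ and apply Taylor's formula. This gives the first equation. The coefficients lie in $\cJ$ by (c) and triangularity, and $K_g(a,\one)=0$ because $\Theta(a,\one)=(w,a)=W(a,\one)$. The remaining statements follow by induction on $n$ from~\eqref{eq:DZ} and the chain rule.
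\end{proof}

\subsection{Admissible series}

\begin{definition}
A series $\tau=e^{F/\e^2}$ is \emph{admissible} if
\[
F=F_{\mathrm{aff}}(t)+\tfrac12W^\circ(t,t)+G(\bar t^{\,\circ},\e),\qquad G=\sum_{d\geq3}G_d,
\]
where $F_{\mathrm{aff}}$ is affine in $t$ with coefficients in $\C[[\e]]$, and $G_d(q,\e)$ is a homogeneous polynomial of degree $d$ in $\e$ and finitely many components of $q=\sum_k q_kz^k$. We put
\[
\cA_\tau(y)=e^{G(\e y,\e)/\e^2}\in1+\e\,\C[y][[\e]].
\]
\end{definition}

By~\eqref{eq:Givental} and the genus expansion of $\cA$, the potential $\cD$ is admissible with $\cA_\cD=\cA$.

\begin{lemma}\label{lem:exist}
Every tau-function is admissible. Every element of $H[[x,\e]]$ with constant term $v^\circ$ is the initial datum $w(x\one)$ of a tau-function.
\end{lemma}

\begin{proof}
The derivatives of order $n\geq2$ of $F$ at $t=0$ are the values of~\eqref{eq:K} on the jets of $w$ at $t=0$. Expand them in $w(0)-v^\circ=O(\e)$. By~\eqref{eq:DW}, apart from the term $W^\circ$, we get finite forms in the $\bar y^\circ$. This is admissibility.

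Given an initial datum, let $\iota\colon\cJ[[\e]]\to\C[[\e]]$ be the evaluation on its jets at $x=0$. Define $F$ by taking $\iota$ of the symmetric forms~\eqref{eq:K} as its derivatives at $t=0$. Then $\p_y\p_{y'}F=\iota\, e^{\p_t}\Theta(y,y')$. The homomorphism $\iota\, e^{\p_t}$ commutes with $\p_x$ and sends $w$ to $w(t)$, so it equals $\ev_\tau$. Thus $\tau$ is a tau-function, with the given initial datum.
\end{proof}

\section{The period vectors}\label{sec:periods}

\subsection{Definition and main properties}
Cut the $\lambda$-plane along $N$ disjoint parallel rays starting at the points $u_i(v)$. Let $\cX\subset M\times\C$ be the complement of the cuts. It is simply connected, and we fix on it a branch of each $s_i=\sqrt{2(\lambda-u_i)}$. By a \emph{period vector} we mean a series $\cf=\sum_{l\in\Z}I^{(l)}(-z)^l$ whose coefficients are holomorphic maps $\cX\to H$ with
\begin{equation}\label{eq:period}
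\p_\lambda I^{(l)}=I^{(l+1)},\qquad D_aI^{(l)}=-a\bullet I^{(l+1)} .
\end{equation}
We do not require homogeneity. The basic examples are
\begin{equation}\label{eq:fi}
\cf_i=\sum_lI_i^{(l)}(-z)^l=R\,\ck_i(s_i),\qquad \ck_i(s)=\sum_{l\in\Z}\kappa^{(l)}(s)(-z)^l\,e_i,
\end{equation}
where $\kappa^{(l)}=(-1)^l(2l-1)!!\,s^{-2l-1}$ and $\kappa^{(-l-1)}=s^{2l+1}/(2l+1)!!$ for $l\geq0$. The series $I^{(l)}_i\in s_i^{-2l-1}H[[s_i^2]]$ converge, satisfy~\eqref{eq:period}, and solve the Fuchsian system
\begin{equation}\label{eq:Fuchs}
(\cU-\lambda)\p_\lambda I^{(l)}=(\mu+l+\tfrac12)I^{(l)},
\end{equation}
so they extend to $\cX$; see~\cite[Lecture 5]{Dub} and~\cite[Section 6]{Giv03}.

\subsection{One-point period vectors}

\begin{definition}
A period vector $\cf$ is a \emph{one-point period vector} if, for every $i$, the difference $\cf-\cf_i$ extends holomorphically to a neighbourhood of $\lambda=u_i$.
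\end{definition}

\begin{proposition}
One-point period vectors exist.
\end{proposition}

\begin{proof}
Enclose the cuts in disjoint half-strips that do not depend on $v\in M$. Let $C_i$ be the boundary of the $i$-th half-strip, oriented with the exterior on its left. By~\eqref{eq:Fuchs} there is $l_0$ such that $I_i^{(l)}=O(1/\lambda)$ at infinity for $l\geq l_0$, uniformly in $v$. For such $l$, and $\lambda$ outside the half-strips, put
\[
I^{(l)}(v,\lambda)=\frac1{2\pi\sqrt{-1}}\sum_{i=1}^N\int_{C_i}\frac{I_i^{(l)}(v,\zeta)}{\zeta-\lambda}\,d\zeta .
\]
Equations~\eqref{eq:period} follow by differentiating under the integral and integrating by parts. The continuation of $I^{(l)}$ across $C_i$ equals $I_i^{(l)}$ plus the same sum of integrals with $\lambda$ inside. So $I^{(l)}$ extends to $\cX$, and $I^{(l)}-I^{(l)}_i$ is holomorphic in the whole $i$-th half-strip.

Now descend in $l$. The $H$-valued form $I^{(l)}d\lambda-dv\bullet I^{(l)}$ is closed, by~\eqref{eq:period} and the axioms of a Frobenius manifold. Let $I^{(l-1)}$ be a primitive on $\cX$. It satisfies~\eqref{eq:period}, and $I^{(l-1)}-I_i^{(l-1)}$ is holomorphic in the $i$-th half-strip because its differential is.
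\end{proof}

\begin{remark}\label{rem:Gram}
If the constant matrix $\big(I_i^{(0)},(\lambda-\cU)I_j^{(0)}\big)$ is invertible, a linear combination of the $\cf_i$ is a one-point period vector. This is Dubrovin's choice in~\cite{Dub}. For the Catalan manifold the matrix is degenerate and, with suitable signs of the $e_i$, one can take $\cf=\cf_1$, as in~\cite{CLPS21}.
\end{remark}

We fix a one-point period vector $\cf$.

\subsection{The superpotential}
For each $i$ glue to $\cX$ a family of small discs $\{(v,s_i):|s_i|<\delta\}$, along the half-discs given by the chosen branch of $s_i$. We obtain a family of connected Riemann surfaces over $M$ with sections $P_i=\{s_i=0\}$. From now on $d$ is the differential along the fibres. The $I^{(l)}$ are meromorphic on this family, with poles only at the $P_i$, and they are holomorphic for $l<0$. Near $P_i$, for $h\in H[z]$,
\begin{equation}\label{eq:local}
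\begin{gathered}
I^{(0)}=e_i/s_i+O(1),\\
\Omega(\cf,h)=\sum_{l\geq0}(I^{(-l-1)},h_l)=\Omega(\cf,h)|_{P_i}+(e_i,h_0)s_i+O(s_i^2).
\end{gathered}
\end{equation}
Put $p=\Omega(\cf,\one)$. By~\eqref{eq:local} the zeros of $dp$ do not meet the $P_i$. We remove these zeros and call the resulting family $\Sigma$. Then $(v,p)$ are local coordinates everywhere on $\Sigma$. The function $\lambda=\lambda(p,v)$ is the \emph{superpotential}. Its critical points are the $P_i$, they are simple, and the critical values are the $u_i$.

\begin{lemma}\label{lem:inv}
For $h\in H[z]$ we have
\[
h=\sum_{i=1}^N\res_{P_i}\cf_+\,d\Omega(\cf,h),\qquad d\Omega(\cf,zh)=\Omega(\cf,h)\,d\lambda .
\]
\end{lemma}

\begin{proof}
The second formula follows from~\eqref{eq:period}. For the first, write $\cf=\cf_i+\cg$ near $P_i$. The form $\cg_+d\Omega(\cf,h)$ is holomorphic, and $(\cf_i)_+d\Omega(\cg,h)$ changes sign under $s_i\mapsto-s_i$. So in the $i$-th residue we may replace $\cf$ by $\cf_i$. Since $\res_{s=0}\kappa^{(m)}\kappa^{(n)}s\,ds=(-1)^m\delta_{m+n,0}$, Equation~\eqref{eq:fi} gives, for $a\in H$,
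\[
\sum_i\res_{P_i}I_i^{(k)}\,(I_i^{(-l)},a)\,d\lambda=(-1)^k\sum_{m+n=k-l}(-1)^nR_mR_n^*\,a=(-1)^k\delta_{kl}\,a .
\]
Put $a=h_l$, multiply by $(-z)^k$, and sum over $k,l\geq0$.
\end{proof}

\section{The vertex operators}\label{sec:vertex}

\subsection{The period vector for large $\lambda$}
Fix a point $\lambda_0$ at a distance greater than $r=4C$ from the cuts, with $C$ as in~\eqref{eq:Sbound}.

\begin{lemma}\label{lem:infty}
For $\lambda$ near $\lambda_0$ the coefficients of $\cf_\infty=S^{-1}\cf=\sum_lI_\infty^{(l)}(-z)^l$ converge and do not depend on $v$. Put
\[
\xi=(\cf_\infty)_+,\qquad c(\lambda)=\exp\Big(-\int_{\lambda_0}^\lambda(I^{(0)}_\infty,I^{(0)}_\infty)\,d\lambda\Big),\qquad E=c\,e^{W(\xi,\xi)} .
\]
Then, with all sums converging uniformly on $M$,
\begin{equation}\label{eq:xi}
\bar\xi=\cf_+,\qquad \Omega(\cf_\infty,y)-W(\xi,y)=\Omega(\cf,\bar y),\qquad \p_\lambda\log E=-(I^{(0)},I^{(0)}).
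\end{equation}
The form $E\,d\lambda$ extends to a holomorphic form on $\Sigma$ without zeros.
\end{lemma}

\begin{proof}
Cauchy's inequality gives $I^{(k)}=O(k!\,r^{-k})$, and then~\eqref{eq:Sbound} gives $I_\infty^{(k)}=O(k!\,(r-C)^{-k})$. With~\eqref{eq:Sbound} these bounds make all the sums below absolutely and uniformly convergent. By~\eqref{eq:flat} and~\eqref{eq:period} we have $D_a\cf_\infty=0$.

Next, $S\xi=\cf-S(\cf_\infty)_-$, so $\bar\xi=\cf_+$ and
\[
W(y,\xi)=\Omega(\bar y,\cf)-\Omega(Sy,S(\cf_\infty)_-)=\Omega(\bar y,\cf)-\Omega(y,\cf_\infty).
\]
Since $\p_\lambda\xi=-[\xi/z]_+$, the third formula follows from~\eqref{eq:Wstring}. It extends $E$ to $\cX$. By~\eqref{eq:local} the form $d\log(s_iE)$ is holomorphic at $P_i$, and $E\,d\lambda=s_iE\,ds_i$.
\end{proof}

For instance, for Dubrovin's choice in Remark~\ref{rem:Gram} and $\rho=0$ we have $I^{(l)}_\infty=\lambda^{-\mu-l-1/2}\,\Gamma(\frac12-\mu-l)^{-1}a$ with a constant vector $a$. In general we define the vertex operators by
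\[
(\Gamma^\pm\tau)(t)=e^{\pm\Omega(\cf_\infty,t)/\e}\,\tau(t\mp\e\xi).
\]

\subsection{Conjugation by $S$}
We divide the integrand of~\eqref{eq:introH} by the factor $\tau(t)^2$, which does not depend on $\lambda$, and define it by its Taylor expansion:
\begin{equation}\label{eq:omega}
\begin{aligned}
\omega_\tau&=c(\lambda)\,\frac{(\Gamma^+\tau)(t+\e y)\,(\Gamma^-\tau)(t-\e y)}{\tau(t)^2}\,d\lambda\\
&=c(\lambda)\exp\Big(2\Omega(\cf_\infty,y)+\sum_{n=2,4,\dots}\frac{2\e^{n-2}}{n!}\,\p_{y-\xi}^nF\Big)d\lambda .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:S}
Let $\tau$ be admissible, and put $q=\bar t^{\,\circ}$, $h=\bar y^\circ$. Then
\begin{equation}\label{eq:omegaG}
\omega_\tau=E^\circ\exp\Big(W^\circ(y,y)+2\Omega(\cf^\circ,h)+\sum_{n=2,4,\dots}\frac{2\e^{n-2}}{n!}\,\p^n_{h-\cf^\circ_+}G(q,\e)\Big)d\lambda ,
\end{equation}
where $G$ is differentiated in $q$. The coefficient of each monomial in $t,y,\e$ converges near $\lambda_0$, continues to the cut plane, and is meromorphic in $s_i$ at each $P_i$.
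\end{proposition}

\begin{proof}
The affine part of $F$ does not enter~\eqref{eq:omega}, and the formula follows from~\eqref{eq:xi}. The term $G_d$ contributes a homogeneous polynomial of degree $d-2\geq1$ in $(q,\e)$ to the exponent. So each coefficient is $E^\circ d\lambda$ times a polynomial in the components of the $I^{(l)}(v^\circ,\lambda)$.
\end{proof}

\subsection{Conjugation by $R$}
For a series $\cg$ and $Z\in\C[y]$ put $(\Gamma^\cg Z)(y)=e^{\Omega(\cg,y)}Z(y-\cg_+)$. The coefficient of $z^{-l-1}$ in $\ck_i$ and in $\cf_i$ is $O(s_i^{2l+1})$. Hence $\Gamma^{\pm\ck_i}$ and $\Gamma^{\pm\cf_i}$ map $\C[y]$ to $\C[y]((s_i))$, and $V(\ck_i,\ck_i)\in s_i^2\,\C[[s_i^2]]$. The next formula is due to Givental~\cite{Giv03}.

\begin{lemma}\label{lem:R}
At $v^\circ$ we have $\hat R\,\Gamma^{\pm\ck_i}=e^{V(\ck_i,\ck_i)/2}\,\Gamma^{\pm\cf_i}\hat R$.
\end{lemma}

\begin{proof}
Let $\ck=\pm\ck_i$ and $\eta=-R^{-1}[R\ck_-]_+$, so that $\Omega(\cg,\eta)=V(\ck,\cg)$ for all $\cg$. Then
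\[
e^\Delta\big(e^{\Omega(\ck,y)}Z(y-\ck_+)\big)=e^{V(\ck,\ck)/2}\,e^{\Omega(\ck,y)}\,(e^\Delta Z)(y-\ck_++\eta),
\]
and all sums converge $s_i$-adically. Replace $y$ by $R^{-1}y$ and use $R(\ck_+-\eta)=[R\ck]_+$.
\end{proof}

\section{The Hirota quadratic equations for the descendent potential}\label{sec:HQE}

\subsection{Definition of the Hirota quadratic equations}
Let $\gamma_i$ be a loop that runs in the cut plane from $\lambda_0$ to a point near $u_i^\circ$, encircles $u_i^\circ$ counterclockwise, and returns. Put $\gamma=\gamma_1^2\cdots\gamma_N^2$.

\begin{definition}
An admissible series $\tau$ satisfies the \emph{Hirota quadratic equations} if $\oint_\gamma\lambda^m\omega_\tau=0$ for all $m\geq0$, coefficientwise in $t,y,\e$.
\end{definition}

By Proposition~\ref{prop:S} the integrand returns to its initial branch after each $\gamma_i^2$, and the integral is $2\pi\sqrt{-1}$ times the sum of the residues at the $P_i$. A polynomial in $\lambda$ can have arbitrary finite jets at the distinct points $u_i^\circ$. So the Hirota equations are equivalent to
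\begin{equation}\label{eq:HQEloc}
\res_{P_i}\lambda^m\omega_\tau=0,\qquad m\geq0,\quad i=1,\dots,N .
\end{equation}

\subsection{Proof of the Hirota equations}
Let $\cT\in\C[y][[\e]]$ be a product of $N$ tau-functions of KdV, the $i$-th one in the times $(y_l,e_i)/(2l+1)!!$. The bilinear identity of KdV, see~\cite{DJKM} or~\cite[Section 3]{Giv03}, says that for each $i$ the Laurent series
\begin{equation}\label{eq:KdV}
(\Gamma^{\ck_i}\cT)(y')\,(\Gamma^{-\ck_i}\cT)(y'')
\end{equation}
contains no odd negative powers of $s_i$.

\begin{theorem}\label{thm:D}
Let $\tau$ be admissible, with $\cA_\tau=\hat R\cT$ for such a product $\cT$. Then $\tau$ satisfies the Hirota quadratic equations. In particular, $\cD$ does.
\end{theorem}

\begin{proof}
We work at $v^\circ$ and write $s=s_i$. Substitute $q=\e(y'+y'')/2$ and $h=(y'-y'')/2$ in~\eqref{eq:omegaG}. This substitution is injective. Up to an invertible factor independent of $\lambda$, it turns $\omega_\tau$ into the ancestor expression
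\begin{equation}\label{eq:anc}
E\,(\Gamma^{\cf}\cA_\tau)(y')\,(\Gamma^{-\cf}\cA_\tau)(y'')\,d\lambda .
\end{equation}
Write $\cf=\cf_i+\cg$, where $\cg=\sum_lJ^{(l)}(-z)^l$ has coefficients in $H[[s^2]]$. Then $\Gamma^{\pm\cf}=e^{\Omega(\cf_i,\cg_+)}\Gamma^{\pm\cg}\Gamma^{\pm\cf_i}$. By Lemma~\ref{lem:R}, the form~\eqref{eq:anc} equals
\[
\nu\cdot(\Gamma^\cg\otimes\Gamma^{-\cg})(\hat R\otimes\hat R)(\Gamma^{\ck_i}\cT\otimes\Gamma^{-\ck_i}\cT)\,ds,\qquad \nu=sE\,e^{2\Omega(\cf_i,\cg_+)-V(\ck_i,\ck_i)} .
\]

The sum $\Omega(\cf_i,\cg_+)=\sum_{l\geq0}(-1)^l(I_i^{(-l-1)},J^{(l)})$ converges in $\C[[s]]$, and its $\lambda$-derivative telescopes to $(I_i^{(0)},J^{(0)})$. So $\nu$ is an invertible power series, and by~\eqref{eq:xi}
\[
s^{-1}\p_s\log\nu=s^{-2}-(I_i^{(0)},I_i^{(0)})-(J^{(0)},J^{(0)})-\p_\lambda V(\ck_i,\ck_i).
\]
The right-hand side is even in $s$, hence $\nu\in\C[[s^2]]$.

The operator $\nu\cdot(\Gamma^\cg\otimes\Gamma^{-\cg})(\hat R\otimes\hat R)$ is therefore a power series in $s^2$. Applied to~\eqref{eq:KdV} it creates no odd negative powers of $s$. This is~\eqref{eq:HQEloc}.
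\end{proof}

\section{The Hirota quadratic equations and the Dubrovin--Zhang hierarchy}\label{sec:equiv}

\begin{theorem}\label{thm:main}
A series $\tau$ is a tau-function of the Dubrovin--Zhang hierarchy if and only if it is admissible and satisfies the Hirota quadratic equations.
\end{theorem}

\subsection{From the hierarchy to the Hirota equations}\label{sec:univ}
Let $\cK$ be the ring of polynomials in $w_x,w_{xx},\dots$ whose coefficients are meromorphic functions on $\Sigma$ with poles only at the $P_i$. The derivations $\p_y$ act on $\cK[[\e]]$ at fixed $\lambda$. The map $\ev_\tau$ extends to $\cK[[\e]]$ by Taylor expansion in $w$ at fixed $\lambda$, and $\ev_\cD$ remains injective. A residue at $P_i$ is an integral over a loop in the $\lambda$-plane that can be kept fixed when $w$ varies slightly. So it commutes with $\ev_\tau$ and with $\p_y$.

Define an element of $\cK[[\e,y]]\,d\lambda$ by
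\[
\omega=E\exp\Big(W(y,y)+2\Omega(\cf,\bar y)+\sum_{n=2,4,\dots}\frac{2\e^{n-2}}{n!}K^{(n)}(\bar y-\cf_+,\dots,\bar y-\cf_+)\Big)d\lambda .
\]
For every tau-function $\tau$ we have $\omega_\tau=\ev_\tau\omega$. Near $\lambda_0$ this follows from~\eqref{eq:omega} and Lemmas~\ref{lem:K} and~\ref{lem:infty}, and elsewhere by analytic continuation. Theorem~\ref{thm:D} says that $\ev_\cD$ annihilates $\res_{P_i}\lambda^m\omega\in\cJ[[\e,y]]$. By injectivity,
\begin{equation}\label{eq:univ}
\res_{P_i}\lambda^m\omega=0,\qquad m\geq0,\quad i=1,\dots,N .
\end{equation}
Applying $\ev_\tau$ and using Lemma~\ref{lem:exist}, we obtain the ``only if'' part of Theorem~\ref{thm:main}.

\subsection{The linearised equations}
In this subsection and the next we work at $v^\circ$.

\begin{lemma}\label{lem:lin}
Let $\beta$ be a finite symmetric bilinear form on $H[[z]]$ with values in $\C$. Suppose that, as power series in $h$,
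\[
\res_{P_i}\lambda^m\,e^{2\Omega(\cf,h)}\,\beta(h-\cf_+,h-\cf_+)\,E\,d\lambda=0
\]
for all $i$ and $m$. Then $\beta(h,h')=\sum_i\beta_i\,(h_0,e_i)(h'_0,e_i)$ for some constants $\beta_i$.
\end{lemma}

\begin{proof}
Fix $i$ and $h\in H[z]$, and put $\ell=2\Omega(\cf,h)$, a holomorphic function near $P_i$. The term $\beta(h,h)$ gives no residue. So the part of degree $n$ in $h$ of the hypothesis reads
\begin{equation}\label{eq:Phi}
\res_{P_i}\big[\Phi(\ell,\lambda)\,\beta(\cf_+,\cf_+)-2\,\Phi_\ell(\ell,\lambda)\,\beta(\cf_+,h)\big]E\,d\lambda=0,
\end{equation}
with $\Phi=\ell^n\lambda^m$ and $\Phi_\ell$ its partial derivative in the first argument. The residue depends only on a finite jet of $\Phi$. Hence~\eqref{eq:Phi} holds for every holomorphic germ $\Phi$ in two variables at the point $(\ell(P_i),u_i)$.

Suppose $(h_0,e_i)\neq0$. By~\eqref{eq:local}, $\ell$ is a local coordinate at $P_i$, so $\lambda=\Lambda(\ell)$, and $\Lambda'$ has a simple zero at $P_i$. Take $\Phi=\varphi(\ell)(\Lambda(\ell)-\lambda)$ with $\varphi$ an arbitrary holomorphic germ. The first term of~\eqref{eq:Phi} vanishes identically, and we get
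\[
\res_{P_i}\varphi(\ell)\,\Lambda'(\ell)\,\beta(\cf_+,h)\,E\,d\lambda=0 .
\]
Thus $\beta(\cf_+,h)$ has at most a simple pole at $P_i$. By linearity this holds for all $h$. As $d\lambda$ vanishes at each $P_i$, Lemma~\ref{lem:inv} gives
\[
\beta(zh',h)=\sum_i\res_{P_i}\beta(\cf_+,h)\,\Omega(\cf,h')\,d\lambda=0 .
\]
So $\beta$ depends only on the constant terms of its arguments, and we may replace $\cf_+$ by $I^{(0)}$ in~\eqref{eq:Phi}. Now take $\Phi=\ell-\ell(P_i)$. By~\eqref{eq:local} we get $\beta(e_i,h_0)=(h_0,e_i)\,\beta(e_i,e_i)$, which is the claim.
\end{proof}

\subsection{From the Hirota equations to the hierarchy}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $\tau$ be an admissible solution of the Hirota equations. Its initial datum $w(x\one)$ has constant term $v^\circ$, since $W^\circ(a,\one)=(a,v^\circ)$. By Lemma~\ref{lem:exist} there is a tau-function $\tau'$ with the same initial datum. By Section~\ref{sec:univ} it is also an admissible solution. Move the terms of degree at most $1$ in $q$ from $G$ and $G'$ to the affine parts. It suffices to show that then $G=G'$.

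If not, let $d$ be minimal with $G_d\neq G'_d$, and write $G_d-G'_d=\e^kQ(q)+O(\e^{k+1})$. Here $Q\neq0$ is a homogeneous polynomial of degree $n=d-k\geq2$. By~\eqref{eq:omegaG} the difference $\omega_\tau-\omega_{\tau'}$ starts in degree $d-2$ in $(q,\e)$, and the coefficient of $\e^k$ in this degree is
\[
e^{W(y,y)+2\Omega(\cf,h)}\;\p^2_{h-\cf_+}Q(q)\;E\,d\lambda .
\]
So Lemma~\ref{lem:lin} applies to the Hessian of $Q$ at every point $q$. Since $Q$ is homogeneous of degree at least $2$, it follows that $Q=\sum_iQ_i\,(q_0,e_i)^n$ with constants $Q_i$.

The initial data agree, so $\p_x^{n-1}\p_a(F-F')$ vanishes at $t=0$ for all $a\in H$. Its coefficient of $\e^k$ is $n!\sum_iQ_i\,(\one,e_i)^{n-1}(a,e_i)$. As $(\one,e_i)\neq0$, all $Q_i$ vanish. This contradicts $Q\neq0$.
\end{proof}

\subsection{Solitons}
Theorems~\ref{thm:D} and~\ref{thm:main} turn $N$ solutions of KdV into a solution of the Dubrovin--Zhang hierarchy. For the $A_{n-1}$ singularity this use of Givental's formula is~\cite[Theorem 4]{Giv03}. Here is the simplest instance.

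For $j=1,\dots,n$ fix an index $i_j\in\{1,\dots,N\}$, a number $k_j$ with positive real part, and a constant $c_j$. At the point $v^\circ$ put $\ch_j=\ck_{i_j}(\e k_j)_-$ and
\[
\theta_j=\frac2\e\sum_{l\geq0}\big(I_{i_j}^{(-l-1)},\bar t_l\big)\Big|_{s_{i_j}=\e k_j},\qquad A_{jm}=\alpha_{jm}\,e^{4V(\ch_j,\ch_m)},
\]
where $\alpha_{jm}=(k_j-k_m)^2/(k_j+k_m)^2$ if $i_j=i_m$, and $\alpha_{jm}=1$ otherwise.

\begin{corollary}
The series
\[
\tau=e^{W^\circ(t,t)/2\e^2}\sum_{J\subset\{1,\dots,n\}}\ \prod_{j\in J}c_je^{\theta_j}\prod_{j,m\in J,\ j<m}A_{jm}
\]
is a tau-function of the Dubrovin--Zhang hierarchy whenever the sum over $J$ has a non-zero constant term.
\end{corollary}

\begin{proof}
The coefficient of $\bar t_l$ in $\theta_j$ is $O(\e^{2l})$, so $\tau$ is admissible. Since $\hat R\,e^{\Omega(\cg,y)}=e^{V(\cg,\cg)/2}e^{\Omega(R\cg,y)}$, the series $\cA_\tau$ is a constant multiple of $\hat R\cT$, where
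\[
\cT=\sum_J\ \prod_{j\in J}c_je^{2\Omega(\ch_j,y)-2V(\ch_j,\ch_j)}\prod_{j,m\in J,\ j<m}\alpha_{jm}.
\]
This is a product of $N$ soliton tau-functions of KdV.
\end{proof}

\section{The Lax formulation of the Dubrovin--Zhang hierarchy}\label{sec:Lax}

\subsection{The wave functions}\label{sec:wave}
The wave functions of a tau-function are $\Psi^\pm=\Gamma^\pm\tau/\tau$. We need only their logarithmic derivatives
\[
\e\p_y\log\Psi^\pm=\pm\Omega(\cf_\infty,y)+\sum_{n\geq1}\frac{\e^{n-1}}{n!}\,\p_{\mp\xi}^n\p_yF .
\]
By Lemmas~\ref{lem:K} and~\ref{lem:infty}, these are the images under $\ev_\tau$ of
\begin{equation}\label{eq:b}
b_y^\pm=\pm\Omega(\cf,\bar y)+\sum_{n\geq1}\frac{\e^{n-1}}{n!}K^{(n+1)}(\mp\cf_+,\dots,\mp\cf_+,\bar y)\in\cK[[\e]].
\end{equation}
Let $\omega_0=\omega|_{y=0}=(1+O(\e))E\,d\lambda$. The identities $\p_yb^\pm_{y'}=\p_{y'}b^\pm_y$ and $\e\p_y\omega_0=(b_y^++b_y^-)\omega_0$ are clear after applying $\ev_\cD$, so they hold in $\cK[[\e]]$.

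We therefore regard $\Psi^\pm$ as the generators of free $\cK[[\e]]$-modules on which the operators $\e\p_y$ act and commute, with $\e\p_y\Psi^\pm=b_y^\pm\Psi^\pm$. The pairings
\[
\langle\varphi\Psi^+,\varphi'\Psi^-\rangle_i=\res_{P_i}\varphi\varphi'\omega_0\in\cJ[[\e]]
\]
satisfy the Leibniz rule for $\e\p_y$.

\begin{lemma}\label{lem:bilinear}
For all monomials $X,Y$ in the operators $\e\p_y$, all $m\geq 0$, and all $i$, we have $\langle\lambda^mX\Psi^+,Y\Psi^-\rangle_i=0$.
\end{lemma}

\begin{proof}
By Taylor's formula, the image of $\langle\lambda^me^{\e\p_y}\Psi^+,e^{-\e\p_y}\Psi^-\rangle_i$ under $\ev_\cD$ is
\[
\frac{\cD(t)^2}{\cD(t+\e y)\cD(t-\e y)}\,\res_{P_i}\lambda^m\omega_\cD=0 .
\]
So this pairing vanishes. Applying $e^{\e\p_{y'}}$ replaces $y$ and $-y$ by the independent vectors $y'+y$ and $y'-y$. It remains to expand in them.
\end{proof}

\subsection{The symbols}
We write $\Psi=\Psi^+$ and $\chi=b^+_\one=p+O(\e)$. Since $(w,p)$ are local coordinates on $\Sigma$, we can view $A\in\cK[[\e]]$ as a function of $p$ and the jets of $w$. We then call it a \emph{symbol}, and write $\tilde\p_y$, $\tilde\p_x$ for the derivations at fixed $p$. A symbol is \emph{regular} if it has no poles at the $P_i$. Symbols are multiplied by the usual rule
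\[
A\circ B=\sum_{n\geq0}\frac{\e^n}{n!}\,\p_p^nA\;\tilde\p_x^nB,
\]
and the regular ones form a subalgebra. A symbol acts on $\Phi\in\cK[[\e]]\Psi$ by
\begin{equation}\label{eq:action}
A\cdot\Phi=\sum_{n\geq0}\p_p^nA\;[\theta^n]\big(e^{-\theta p}\,e^{\theta\e\p_x}\Phi\big),
\end{equation}
where $[\theta^n]$ extracts a coefficient. For $\Phi=\varphi\Psi$ we have
\[
e^{-\theta p}e^{\theta\e\p_x}\Phi=(e^{\theta\e\p_x}\varphi)\exp\Big(\theta(\chi-p)+\sum_{k\geq2}\frac{\theta^k\e^{k-1}}{k!}\p_x^{k-1}\chi\Big)\Psi .
\]
So the $n$-th term of~\eqref{eq:action} is divisible by $\e^{\lceil n/2\rceil}$, and the sum converges. If $A=\sum_jA_jp^j$ is a polynomial with $A_j\in\cJ$, then $A\cdot\Phi=\sum_jA_j(\e\p_x)^j\Phi$.

\begin{lemma}\label{lem:module}
The map $A\mapsto A\cdot\Psi$ is a bijection $\cK[[\e]]\to\cK[[\e]]\Psi$, and
\[
(A\circ B)\cdot\Phi=A\cdot(B\cdot\Phi),\qquad \e\p_y(A\cdot\Phi)=(\e\tilde\p_yA)\cdot\Phi+A\cdot\e\p_y\Phi .
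\]
\end{lemma}

\begin{proof}
The first claim holds because $A\cdot\Psi=(A+O(\e))\Psi$. The two identities hold for symbols in $\cJ[p]$, which act as differential operators. At each order in $\e$, both sides are differential expressions of finite order in $A$ and $B$. At a point of $\Sigma$ away from the $P_i$, any finite jet of a symbol is the jet of an element of $\cJ[p]$. So the identities hold in general.
\end{proof}

\subsection{The Fundamental Lemma}

\begin{lemma}\label{lem:fund}
A symbol $A$ is regular if and only if $\langle A\cdot\Psi,(\e\p_x)^j\Psi^-\rangle_i=0$ for all $j\geq0$ and all $i$.
\end{lemma}

\begin{proof}
Let $A$ be regular, and fix $i$, $j$, and an order in $\e$. Up to this order the integrand is a finite sum of derivatives $\p_p^nA$ multiplied by forms with poles of bounded order. So the residue does not change if we replace $A$ by its Taylor polynomial in $p-p|_{P_i}$ of sufficiently high degree. This polynomial acts as a differential operator with coefficients independent of $\lambda$, and the residue vanishes by Lemma~\ref{lem:bilinear}.

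Conversely, suppose that the pairings vanish for $A=\sum_k\e^kA_k$, and that $A_0,\dots,A_{k-1}$ are regular. By the first part we may subtract these terms. The coefficient of $\e^k$ then gives $\res_{P_i}A_k\,(-p)^jE\,d\lambda=0$ for all $j$. Since $p$ is a local coordinate at $P_i$ and $E\,d\lambda$ has no zero there, $A_k$ is regular.
\end{proof}

\subsection{The Lax equations}

\begin{theorem}\label{thm:Lax}
There are unique symbols $L$ and $B_y$, $y\in H[z]$, such that
\begin{equation}\label{eq:linear}
L\cdot\Psi=\lambda\Psi,\qquad B_y\cdot\Psi=\e\p_y\Psi .
\end{equation}
They are regular, $L=\lambda(p,w)+O(\e)$, and $B_y=\Omega(\cf,\bar y)+O(\e)$. The flows of the Dubrovin--Zhang hierarchy satisfy
\begin{equation}\label{eq:Lax}
\e\tilde\p_yL=[B_y,L],\qquad \e\tilde\p_yB_{y'}-\e\tilde\p_{y'}B_y=[B_y,B_{y'}] .
\end{equation}
Conversely, $\p_y$ is the only evolutionary derivation of $\cJ[[\e]]$ that satisfies the first equation in~\eqref{eq:Lax}.
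\end{theorem}

\begin{proof}
Existence, uniqueness, and the leading terms follow from Lemma~\ref{lem:module}. By Lemma~\ref{lem:bilinear}, both $\lambda\Psi$ and $\e\p_y\Psi$ pair to zero with all $(\e\p_x)^j\Psi^-$. So $L$ and $B_y$ are regular by Lemma~\ref{lem:fund}.

Apply $\e\p_y$ to the first equation in~\eqref{eq:linear}. Multiplication by $\lambda$ commutes with the action of symbols, so
\[
(\e\tilde\p_yL+L\circ B_y)\cdot\Psi=\lambda\,B_y\cdot\Psi=(B_y\circ L)\cdot\Psi .
\]
Lemma~\ref{lem:module} gives the first equation in~\eqref{eq:Lax}. The second follows in the same way from $[\e\p_y,\e\p_{y'}]\Psi=0$.

If two derivations satisfy the first equation, their difference annihilates $L$ at fixed $p$. Suppose it sends $w$ to $\e^kX+O(\e^{k+1})$, with $X\in H\otimes\cJ$. Then the derivative of $\lambda(p,w)$ along $X$ vanishes. At the critical point $P_i$ this derivative equals $D_Xu_i$. The $u_i$ are coordinates, so $X=0$.
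\end{proof}

The operators $B_{\alpha,k}$ of the Introduction are the $B_y$ with $y$ equal to $z^k$ times a basis vector of $H$.

\begin{remark}
Write $I=I^{(0)}$, so that $\p_p=(I,\one)^{-1}\p_\lambda$. The coefficients of $L$ and $B_y$ are polynomials over $\cJ$ in $\lambda$, $(I,\one)^{-1}$, and the components of the $I^{(l)}$. For instance, $\chi=p+\frac\e2(w_x\bullet I,I)+O(\e^2)$ and
\[
L=\lambda+\frac\e2\big(\lambda_{pp}\,(w_x,I)-\lambda_p\,(w_x\bullet I,I)\big)+O(\e^2).
\]
The two terms in the brackets have simple poles at $P_i$, and these cancel.
\end{remark}

\subsection{The hierarchy from the Lax operator}
Let $K_1,K_2,\dots$ be any finite symmetric bilinear forms with values in $\cJ$ such that $K_g(a,\one)=0$ for $a\in H$. Equations~\eqref{eq:K}, \eqref{eq:DZ}, \eqref{eq:b}, \eqref{eq:action}, and~\eqref{eq:linear} define from them a deformation of the principal hierarchy and symbols $L$, $B_y$. In general these symbols have poles. Let $L^{<g}$ and $B_y^{<g}$ be their coefficients of $\e^{2g}$, computed with $K_g,K_{g+1},\dots$ replaced by zero.

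\begin{theorem}\label{thm:recursion}
The symbols $L$ and $B_y$ are all regular if and only if the $K_g$ are those of the Dubrovin--Zhang hierarchy. These are given recursively, for $h,y\in H[z]$, by
\begin{align}
K_g(zh,\one)&=-\sum_{i=1}^N\res_{P_i}L^{<g}\,\Omega(\cf,h)\,dp,\label{eq:rec1}\\
K_g(h,\bar y)&=\sum_{i=1}^N\res_{P_i}\Big(B_y^{<g}+K_g(\cf_+,\one)\,\p_p\Omega(\cf,\bar y)\Big)\,d\Omega(\cf,h).\label{eq:rec2}
\end{align}
\end{theorem}

\begin{proof}
By~\eqref{eq:b}, the form $K_g$ first enters $b^+_y$ at order $\e^{2g}$, through the single term $-K_g(\cf_+,\bar y)$. So, by~\eqref{eq:action} and~\eqref{eq:linear}, the coefficients of $\e^{2g}$ in $L$ and $B_y$ are
\[
L^{<g}+\lambda_p\,K_g(\cf_+,\one),\qquad B_y^{<g}+K_g(\cf_+,\one)\,\p_p\Omega(\cf,\bar y)-K_g(\cf_+,\bar y).
\]
Suppose they are regular. Multiply the first by $\Omega(\cf,h)\,dp$ and the second by $d\Omega(\cf,h)$, and sum the residues at the $P_i$. Both sums vanish, and Lemma~\ref{lem:inv} turns them into~\eqref{eq:rec1} and~\eqref{eq:rec2}.

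Equation~\eqref{eq:rec1} and the condition $K_g(a,\one)=0$ determine $K_g(\,\cdot\,,\one)$ from $K_1,\dots,K_{g-1}$. Then~\eqref{eq:rec2} determines $K_g$. So at most one sequence gives regular symbols, and by Theorem~\ref{thm:Lax} the Dubrovin--Zhang sequence does.
\end{proof}

\begin{remark}
The recursion uses only the genus zero data of $M$, and it never leaves the ring of differential polynomials. For $N=1$ and $\cf=\cf_1$ we have $\lambda=p^2/2+w$ and
\[
L^{<1}=-\frac{w_{xx}}{12p^2}-\frac{w_x^2}{8p^4}.
\]
Equation~\eqref{eq:rec1} gives $K_1(z,1)=w_{xx}/12$ and $K_1(z^2,1)=w_x^2/24$, the familiar genus one terms of KdV.
\end{remark}

\subsection{Lax representation with Schr\"odinger operators}
In WKB analysis an operator reduces near a simple turning point to one of second order~\cite{AKKT}. In our setting this leads to energy-dependent Schr\"odinger operators, of the kind studied for polynomial potentials in~\cite{AF}. A prime now denotes $\p_x$ at fixed $\lambda$.

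\begin{theorem}\label{thm:Schr}
For each $i$ there are series $U_i$ and $A_{i,y}$ in $\e$, whose coefficients are differential polynomials in $w$ holomorphic in $(w,\lambda)$ near $\lambda=u_i$, with $U_i=(I_i^{(-1)},\one)^2+O(\e)$ and with the following property. The flow $\p_y$ of the Dubrovin--Zhang hierarchy is equivalent to the $N$ equations
\begin{equation}\label{eq:Schr}
\p_yU_i=A_{i,y}U_i'+2A_{i,y}'U_i-\tfrac12\e^2A_{i,y}''' ,
\end{equation}
which express the compatibility of $\e^2\psi''=U_i\psi$ and $\p_y\psi=A_{i,y}\psi'-\frac12A_{i,y}'\psi$.
\end{theorem}

\begin{proof}
The proofs of~\eqref{eq:HQEloc} for $\cD$ and of Lemma~\ref{lem:bilinear} at the point $P_i$ use only that $\cf$ is a period vector with $\cf-\cf_i$ holomorphic at $u_i$. So we may take $\cf=\cf_i$ and work near $P_i$. The involution $s_i\mapsto-s_i$ then changes the signs of $\cf$ and of $\varrho=\omega_0/d\lambda$, and it interchanges $b_y^+$ and $b_y^-$. Let $\sigma_y$ be the odd part of $b_y^+$, and write $b_\one^\pm=\vartheta\pm\sigma$. Thus $\sigma=p+O(\e)$ and $2\vartheta=\e\varrho'/\varrho$.

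If $\res_{P_i}\lambda^m\varphi\,d\lambda=0$ for all $m$, then the even part of $\varphi$ is holomorphic in $(w,\lambda)$. So Lemma~\ref{lem:bilinear} with $X=\e\p_y$ and $Y=1$ shows that $\varrho\sigma_y$ is holomorphic. In particular $\varrho\sigma=Ep+O(\e)$ is holomorphic and invertible, and $A_{i,y}=\sigma_y/\sigma$ is holomorphic.

Now take $X=(\e\p_x)^2$ and $Y=\e\p_x$, and divide by $\varrho\sigma$. We find that $\vartheta^2-\sigma^2+\e\vartheta\sigma'/\sigma-\e\vartheta'$ is holomorphic. In terms of the holomorphic series $\phi=\e(\varrho\sigma)'/(2\varrho\sigma)=\vartheta+\e\sigma'/(2\sigma)$, this expression equals $\phi^2-\e\phi'-U_i$, where
\[
U_i=\sigma^2+\e^2\Big(\frac{\sigma'}{2\sigma}\Big)^2-\e^2\Big(\frac{\sigma'}{2\sigma}\Big)' .
\]
Hence $U_i$ is holomorphic.

We have $\p_y\sigma=\sigma_y'=(A_{i,y}\sigma)'$. Therefore $\psi=(\varrho\sigma)^{-1/2}\Psi$, whose logarithmic derivatives are $\p_y\log\psi=\sigma_y/\e-\p_y\sigma/(2\sigma)$, solves both linear equations. This gives~\eqref{eq:Schr}. Finally, the leading term of $U_i$ is $2(e_i,\one)^2(\lambda-u_i)+O((\lambda-u_i)^2)$. So the leading term $X$ of a derivation that annihilates all $U_i$ satisfies $D_Xu_i=0$ for all $i$, and the equations~\eqref{eq:Schr} determine the flow.
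\end{proof}

\end{document}
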